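# Orthogonal Spiders and Generalized Confluence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Invariants of tensor products of spin representations of $U_q(\mathfrak{so}_N)$ can be drawn as tetravalent planar webs. For every $N\ge5$ we give a finite presentation of this spider in which each relator involves one vertex or one face, and we prove that the spectral sequence of its vertex filtration converges on the first page. This PBW theorem was known for $N=5$ (Kuperberg) and $N=6$ (Hagemeyer). The proof treats webs as dual to sections on strata of an orthogonal Grassmannian, and shows that these strata are log canonical centers.

We then apply the theorem to the Euclidean building. Minimal webs are block triangular with respect to the Satake basis, for all base points at once. The number of vertices needed to express a Satake vector equals the least area of a disk spanning the corresponding generic polygon.

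## 1. Introduction

Kuperberg [Kup96] presented the representation categories of the rank 2 quantum groups by planar graphs, called webs, modulo local relators. These presentations, called spiders, are confluent: each web simplifies to a unique normal form, and no step adds vertices. Spiders of arbitrary rank have since been found in types $A$ [CKM14], $C$ [BERT21] and $B$ [BER26]. Those theorems show that every relation follows from the relators, but they do not limit how much a web must grow along the way. We prove that in types $B_n$ and $D_n$ there is a finite presentation in which it never has to grow.

### 1.1 Generalized Confluence

From rank 3 on, a relator can have several leading terms, and Hagemeyer [Hag18] replaced confluence by the following condition. Filter webs by their number of vertices, and give a relator, placed inside a larger web, the highest degree of its terms. The presentation is **$E^1$ convergent** if the spectral sequence of the filtered complex (relators) $\to$ (webs) degenerates at the first page. Equivalently, *every relation among webs with at most $c$ vertices is a linear combination of relators of degree at most $c$.*

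Hagemeyer proved this for $A_3=D_3$ and conjectured that his criterion also applies to $B_3$. He also found rank 4 product spiders for which it fails, and suggested that failure might be typical in higher rank. We show that convergence holds for both orthogonal series. The terms in the following statement are defined in Section 2.

**Theorem 1.1.** *Let $N\ge5$, and work over $\mathbb Q(q)$ or at $q=1$. Tetravalent spin webs, modulo the finitely many relators (R1)–(R4), present the category of tensor products of spin modules of $U_q(\mathfrak{so}_N)$. This presentation is $E^1$ convergent.*

*More precisely, let $I$ be the space of invariants with $2m$ spin legs, and choose a reduced diagram $\Gamma_\tau$ for each perfect matching $\tau$ of the legs. Then evaluation gives an isomorphism*
$$\bigoplus_{\operatorname{cr}(\tau)=c}\overline W(\Gamma_\tau)\ \xrightarrow{\ \sim\ }\ \operatorname{gr}_cI. \tag{1}$$
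*Here $\overline W(\Gamma)$ is the space of webs on $\Gamma$ modulo smoothings and relators at faces with at most $N-2$ sides.*

For $N=5$ and $N=6$ these webs are Kuperberg's tetravalent $B_2$ webs and Hagemeyer's contracted $A_3$ webs. As in those cases, the other fundamental representations appear as summands of products of two spin modules, and not as edge labels. The bound $N-2$ is sharp.

Other closely related results are the $\mathfrak{sl}_4$ web basis of [GPPSS23], the bases of symplectic vector invariants in [RW15, BERT21], and the descriptions of spin intertwiners in [Wen20, MS25].

We do not use Hagemeyer's criterion, which allows at most two leading terms in a relator. Instead we pair webs on a fixed graph with functions on a Grassmannian, an idea used in type $A$ by Fraser, Lam and Le [FLL19]. Our strata are complex versions of the cells studied in [HWX14, GP20]. The new steps are that face relators cancel all poles on a stratum, and that the strata are log canonical centers. A vanishing theorem then rules out any further relations.

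### 1.2 The Euclidean Building and Geometric Satake

At $q=1$, the space $I$ has the Satake basis $\{[Z]\}$. It is indexed by the components $Z$ of the varieties of based polygons with spin sides in the Euclidean building of the Langlands dual group. The dual of a tetravalent diagram is a disk tiled by quadrilaterals, and its *area* is the number of tiles.

**Theorem 1.2.** *Each component $Z$ determines a perfect matching $\tau(Z)$, and the following hold.*

1. *A web on $\Gamma_\tau$ involves only vectors $[Z]$ with $\tau(Z)\le\tau$. Taking the coefficients with $\tau(Z)=\tau$ identifies $\overline W(\Gamma_\tau)$ with the span of those $[Z]$.*
2. *The least area of a disk spanning a generic polygon of $Z$ is $\operatorname{cr}(\tau(Z))$. Every reduced diagram for $\tau(Z)$ is the shape of such a disk.*
3. *The webs with at most $c$ vertices span the same space as the Satake vectors of least area at most $c$.*

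The order on matchings does not depend on a base point. Results of this kind were proved for $A_2$ in [FKK13] and for $A_3$ in [Hag18].

## 2. The Spin Spider

This section defines the presentation and finds all relations on a single face. Put $\mathfrak g=\mathfrak{so}_N$ and $n=\lfloor N/2\rfloor$.

### 2.1 Diagrams and Matchings

A **diagram** is a graph in the disk with legs $1,\dots,2m$ on the boundary, tetravalent interior vertices, and possibly closed loops. A **face** is a region that does not meet the boundary. **Strands** go straight through each vertex.

A diagram is **reduced** if its strands are embedded arcs, any two of which cross at most once. It then defines a perfect matching $\tau$, and it has $\operatorname{cr}(\tau)$ vertices, one for each crossing pair of chords. The **top** matching pairs $j$ with $j+m$.

We use the following standard facts; see [CGV96, CIM98], and [Goo80] for the last one.

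**Fact 2.1.**

1. Every diagram can be made reduced by triangle moves, deleting loops and monogons, and replacing bigons by single vertices.
2. Reduced diagrams with the same matching are related by triangle moves.
3. Every reduced diagram can be built from the empty one by inserting cups and attaching crossings at adjacent legs $i,i+1$.
4. A reduced diagram of the top matching is the wiring diagram of a reduced word for $w_0\in S_m$, attached to the first $m$ legs of $m$ nested cups.

Every matching other than the top one has adjacent legs $i,i+1$ on distinct chords that do not cross. Hence every reduced diagram extends to a reduced top diagram by attaching crossings.

For an interval $J$ of legs, let $d_\tau(J)$ count the chords with exactly one end in $J$. Write $\sigma\le\tau$ if $d_\sigma\le d_\tau$. The next proof is a discrete form of an argument of Ivanov [Iva11].

**Lemma 2.2.** *If $\sigma<\tau$, then $\operatorname{cr}(\sigma)<\operatorname{cr}(\tau)$.*

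*Proof.* Move each endpoint of $\sigma$ slightly left or right, independently at random. Let $\langle\sigma,\tau\rangle$ be the expected number of crossings between chords of $\sigma$ and chords of $\tau$. This pairing is symmetric, and $\langle\tau,\tau\rangle=2\operatorname{cr}(\tau)+m/2$.

It is also the sum, over chords $\{a<b\}$ of $\sigma$, of the average of $d_\tau$ on $[a,b]$, $(a,b]$, $[a,b)$ and $(a,b)$. So
$$\langle\sigma,\sigma\rangle\le\langle\sigma,\tau\rangle\le\langle\tau,\tau\rangle.$$
These four values of $d_\tau$ determine whether $\{a,b\}$ is a chord of $\tau$. Equality on the left would therefore force $\sigma=\tau$. ∎

### 2.2 Webs and Relators

The spin modules are $S$ for odd $N$, and $S^\pm$ for even $N$. A **web** is a diagram with oriented edges labeled by spin modules and vertices labeled by invariant tensors. Webs are multilinear in their labels, and morphisms, including duality isomorphisms, slide along edges. Let $W(\Gamma)$ be the span of the webs on $\Gamma$, and let $\operatorname{ev}:W(\Gamma)\to I$ be evaluation. Both spaces are summed over all labelings of the legs.

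A vertex label is a **smoothing** if it is the value of two disjoint arcs.

For $0\le k\le n$, let $\Lambda^k$ be the quantum analogue of $\Lambda^k\mathbb C^N$. A product of two spin modules is a multiplicity-free sum of summands of the $\Lambda^k$. At each corner of an $r$-sided face, decompose the product of the two face edges in this way. The face becomes a sum of **wheels**: closed spin loops with outward edges $\Lambda^{k_1},\dots,\Lambda^{k_r}$, each of which then splits into two legs.

Put $k=\sum k_j$. For odd $N$ there is one wheel of each type $(k_1,\dots,k_r)$, up to scalars. For even $N$ there are none if $k$ is odd, and two if $k$ is even, exchanged by $S^+\leftrightarrow S^-$.

The relators are as follows. They are finite in number once bases of labels are chosen.

- **(R1)** A vertex labeled by a smoothing equals the corresponding pair of arcs.
- **(R2)** A loop, monogon or bigon equals the scalar, arc or single vertex with the same value.
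- **(R3)** A triangle equals a chosen combination of reversed triangles with the same value. Such a combination exists by Corollary 3.4.
- **(R4)** Let $3\le r\le N-2$ and $k<N$. If $k$ is odd or $2\max k_j>k$, the wheel is zero. Otherwise, for even $N$, the two wheels are proportional, with the ratio given by their values.

Let $\overline W(\Gamma)$ be the quotient of $W(\Gamma)$ by the relators (R4) at its faces and by all webs in which some label is a smoothing.

All modules, invariant spaces and projectors used here have forms over $\mathbb Q[q]_{(q-1)}$ that specialize to the classical ones. In particular, the dimensions of invariant spaces do not depend on $q$.

**Lemma 2.3.** *The identities in (R4) hold for every $r\ge3$. At $q=1$ they span the kernel of evaluation on the $r$-gon. For $r\ge N-1$ they involve only webs with a smoothing label.*

*Proof.* For $k<N$, the $SO(N)$-invariants in $(\mathbb C^N)^{\otimes k}$ are spanned by pairings. So $\bigotimes\Lambda^{k_j}$ has no invariants if $k$ is odd or some $2k_j>k$.

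In the remaining case, with $N$ even, all $k_j<n$. The diagram automorphism then acts as an involution on the invariants. It is trivial at $q=1$, because pairings are $O(N)$-invariant, and so it is trivial for generic $q$. It exchanges the two wheels up to scalars, so they are proportional.

Now let $q=1$. Evaluation is a direct sum over the labels of the outward edges, so we may fix the $k_j$. Let $v_A$ denote the Clifford monomials in an orthonormal basis. The wheel takes $v_{A_1}\otimes\dots\otimes v_{A_r}$, where $|A_j|=k_j$, to the spin trace of $v_{A_1}\cdots v_{A_r}$. This is nonzero exactly when the symmetric difference $A$ of the $A_j$ is $\varnothing$ or $[N]$. For even $N$, the two traces are equal in the first case and opposite in the second.

We claim that $A=\varnothing$ occurs if $k$ is even and $2\max k_j\le k$, and that $A=[N]$ occurs if $k\ge N$ and $k\equiv N\pmod 2$. The base cases $k=0$ and $k=N$ are clear. Otherwise lower the two largest $k_j$ by one, which preserves the hypotheses. Choose sets by induction, and add a common new element to those two sets. This is possible because their union has at most $2n-2$ elements. The claim shows that there are no further relations.

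Finally, let $r\ge N-1$ and $k<N$. A corner with $k_j=0$ is a smoothing. If there is no such corner, then $k=r=N-1$. In that case there is no relator for odd $N$ and no wheel for even $N$. ∎

Thus at $q=1$, every relation supported on one face holds in $\overline W(\Gamma)$.

## 3. Webs and the Orthogonal Grassmannian

We now parametrize the webs on a reduced diagram by an open subset of a stratum in the orthogonal Grassmannian. Unless stated otherwise, $q=1$ and the ground field is $\mathbb C$ until Section 4.4.

### 3.1 Strata

Let $M=\mathbb C^{2m}$ have orthonormal basis $e_i$, with coordinate subspaces $M_J$. Let $X$ be the variety of $m$-dimensional isotropic subspaces $L\subset M$, which we call Lagrangians. It has two components. The square of its spinor bundle $\mathcal O(1)$ is the Plücker bundle, and $K_X=\mathcal O(2-2m)$. A **sign change** is a diagonal element of $O(M)$.

Put $d_L(J)=|J|-2\dim(L\cap M_J)$. Choose a basis of $L$ adapted to both flags $L\cap M_{[1,b]}$ and $L\cap M_{[a,2m]}$. Its vectors have distinct first nonzero positions and distinct last nonzero positions. By isotropy, no first position is a last position. So these positions form a perfect matching $\tau$, and $d_L=d_\tau$.

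This partitions $X$ into locally closed strata $X_\tau$, with $\overline X_\tau\subset\bigcup_{\sigma\le\tau}X_\sigma$.

For $0\le k<m$, a Plücker coordinate $\pi_k$ cuts out the divisor $D_k=\{L\cap M_{[k+1,k+m]}\ne0\}$. With $D=\sum D_k$, we have
$$X_{\rm top}=X\setminus D,\qquad K_X+D=\mathcal O(2).$$

Fix $i$ and put $H=M_{[i,i+1]}$. For a line $\lambda\subset H$, define $d_{L,\lambda}$ like $d_L$, but with $e_i$ replaced by $\lambda$ in each $M_{[a,i]}$, and $e_{i+1}$ replaced by $\lambda^\perp$ in each $M_{[i+1,b]}$.

**Lemma 3.1.** *Suppose the chords of $\tau$ at $i,i+1$ cross, and let $\tau'$ be obtained by exchanging these two endpoints. Then $O(H)$ preserves $X_\tau\cup X_{\tau'}$. There is an equivariant morphism $\ell:X_\tau\cup X_{\tau'}\to\mathbb P(H)$ such that $d_{L,\lambda}=d_{\tau'}$ if $\lambda=\ell(L)$, and $d_{L,\lambda}=d_\tau$ otherwise.*

*Proof.* Let $A_a$ and $B_b$ be the projections to $H$ of $L\cap M_{[a,i+1]}$ and $L\cap M_{[i,b]}$. Their dimensions count the chords joining $\{i,i+1\}$ to $[a,i-1]$ and to $[i+2,b]$. Each family is nested, at least one of these spaces is a line, and $A_a\perp B_b$. So the lines among the $A_a$ and $B_b^\perp$ all coincide, and we call this line $\ell(L)$. Now
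$$\dim L\cap(M_{[a,i-1]}\oplus\lambda)=\dim L\cap M_{[a,i-1]}+\dim A_a\cap\lambda,$$
and similarly on the right. When $A_a$ is a line, its chord ends at $i$ in $\tau'$ and at $i+1$ in $\tau$. This gives the formula for $d_{L,\lambda}$. Stability follows from $d_{hL}=d_{L,\,h^{-1}\mathbb Ce_i}$. ∎

In particular $X_{\tau'}=\ell^{-1}(\mathbb Ce_i)$. With $T=SO(H)\setminus\{\pm1\}$, the action map
$$T\times X_{\tau'}\to X_\tau \tag{2}$$
is an étale double cover of the open set where $\ell$ is not isotropic. Also, $X_{\tau'}$ is isomorphic to a closed fiber of $\ell$ in $X_\tau$. By descending induction from the top matching, **every $X_\tau$ is smooth and affine, of pure dimension $\operatorname{cr}(\tau)$.**

### 3.2 Pure Spinors

Let $V=\mathbb C^N$ have orthonormal basis $v_1,\dots,v_N$. If $N$ is odd, adjoin one more orthonormal vector $v_0$. If $N$ is even, omit all references to $v_0$ below. Let $\Delta$ be the irreducible module of the resulting Clifford algebra, with grading operator $\gamma$. As a $\mathfrak g$-module, $\Delta$ is $S^+\oplus S^-$ or $S\oplus S$.

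We label every edge by $\Delta$. For even $N$ this changes nothing. For odd $N$ it tensors $W(\Gamma)$, $\overline W(\Gamma)$ and $I$ with $(\mathbb C^2)^{\otimes2m}$, which does not affect (1).

The operators $\psi_i(v)=\gamma^{\otimes(i-1)}\otimes v\otimes1$ make $\Delta^{\otimes2m}$ a Clifford module for $V\otimes M$. It is the irreducible module tensored with a multiplicity space $\Sigma$, of dimension $1$ for even $N$ and $2^m$ for odd $N$. Let $U_L$ be the subspace killed by $V\otimes L$. The $U_L$ form a bundle $U=\mathcal O(-N)\otimes\Sigma$ on $X$, and distinct fibers intersect in zero.

By skew Howe duality [How95], the $\mathfrak g$-invariants in the irreducible module are the sum of the two irreducible $\mathfrak{so}(M)$-modules whose highest weights are $N$ times a half-spin weight. They are generated by the two families of lines killed by some $V\otimes L$. The Borel–Weil theorem therefore gives:

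**(H)** *The spaces $U_L$ span $I$. Every bundle map from $U$ to a constant vector space is the restriction of a linear map on $I$.*

We need three further properties, which follow from the Clifford relations.

*Pauli operators.* A **Pauli operator** is a nonzero multiple of a tensor product of elements of $\{1,\gamma,v_0,\gamma v_0\}$. These elements span $\operatorname{End}_{\mathfrak g}\Delta$, so they slide along edges. A Pauli operator conjugates $\psi_i(v)$, for $v\in V$, by a sign depending only on $i$. It therefore sends $U_L$ to $U_{\epsilon L}$ for a sign change $\epsilon$, and every $\epsilon$ occurs. The $\psi_i(v_0)$ are Pauli operators that preserve each $U_L$ and act irreducibly on it.

*Rotations.* The rotation $R_i(\theta)\in SO(H)$ is lifted by
$$\rho_i(\theta)=\exp\Big(\frac\theta2\sum_{a=1}^N\psi_{i+1}(v_a)\psi_i(v_a)\Big)=\sum_{s=0}^Nz^{N/2-s}\,\Pi_s,\qquad z=e^{\sqrt{-1}\theta}, \tag{3}$$
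where the $\Pi_s$ are its spectral projectors. It acts only on factors $i,i+1$, and it sends $U_L$ to $U_{R_i(\theta)L}$. The operator $\rho_i(\pi)$ is Pauli. Any Pauli operator conjugates $\rho_i(\theta)$ to $\rho_i(\pm\theta)$. The images of $\Pi_0$ and $\Pi_N$ in $\Delta^{\otimes2}$ are the spaces $U_\lambda$ for the two isotropic lines $\lambda\subset H$. These are trivial $\mathfrak g$-modules, so $\Pi_0$ and $\Pi_N$ are sums of smoothings.

*Pure tensors.* Call a nonzero element of $U_L$ **pure** if it is an eigenvector of $\gamma^{\otimes2m}$. Moving the first tensor factor to the end replaces each $\psi_i(v)$, on such a vector, by $\pm(\gamma\otimes1)\psi_i(v)$. So cyclic rotation preserves purity, and it rotates $L$ up to a sign change.

The pure tensors with two legs form, up to scalars, a basis of $\operatorname{Inv}(\Delta^{\otimes2})$. Pauli operators on either leg permute this basis transitively. We use these tensors as cups. Inserting a cup from $U_\lambda$ sends $U_L$ into $U_{\lambda\oplus\epsilon L}$ for a sign change $\epsilon$. By a dimension count, each $U_{\lambda\oplus L'}$ is the direct sum of the images of such insertions.

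A vertex label is **regular** if it is pure and its Lagrangian has the crossing matching. This notion is invariant under rotation, and regular labels span all labels by (H). Bending two adjacent legs turns a regular label into an operator
$$\rho_i(\theta)\,p\,\big(\alpha+\beta\,\psi_i(v_0)\psi_{i+1}(v_0)\big),\qquad\sin\theta\ne0,\quad p\text{ Pauli}. \tag{4}$$
Indeed, $O(H)$ acts transitively on the Lagrangians that are graphs over $H$, and the $\psi(v_0)$ on two legs generate the fiber containing the identity operator.

A web is **regular** if its labels are regular and its crossing-free strands are pure cups. Regular webs span $W(\Gamma)$.

**Lemma 3.2.** *Let $\Gamma$ be reduced with matching $\tau$, and fix a construction of $\Gamma$ as in Fact 2.1(3). There are an open set $X_\Gamma\subset X_\tau$, stable under sign changes, and a bundle map $s_\Gamma:U|_{X_\Gamma}\to W(\Gamma)$ with these properties: $\operatorname{ev}\circ s_\Gamma=\mathrm{id}$, the map $s_\Gamma$ commutes with Pauli operators, and its image contains every regular web.*

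*Proof.* We induct on the construction. If $\Gamma$ is $\Gamma'$ with a cup inserted, take $X_\Gamma=\{\lambda\oplus L':L'\in X_{\Gamma'}\}$ and insert the cups into $s_{\Gamma'}$.

Suppose $\Gamma$ is $\Gamma'$ with a crossing attached. Write $[a]w$ for the result of attaching a vertex labeled $a$ to $w$. Put $X_\Gamma=T\cdot X_{\Gamma'}$ and
$$s_\Gamma(\rho_i(\theta)u)=[\rho_i(\theta)]\,s_{\Gamma'}(u). \tag{5}$$
By (2), $\theta$ is determined modulo $\pi$. Since $\rho_i(\pi)$ is Pauli, it slides off the new vertex, so (5) is well defined. Equivariance follows from $p\rho_i(\theta)=\rho_i(\pm\theta)p$. For a label (4), the last two factors slide off the vertex and commute with $s_{\Gamma'}$. This proves the last property. ∎

### 3.3 The Open Stratum

Let $u_0\in U_{L_0}$ be the value of $m$ nested cups, and let $O(m)$ act on the first $m$ coordinates. The map $g\mapsto gL_0$ identifies $O(m)$ with $X\setminus D_0$. On each component, $\pi_{m-k}/\pi_0$ is a constant multiple of the lower left $k\times k$ minor $\delta_k(g)$. So $X_{\rm top}$ consists of the orthogonal matrices in the big Bruhat cell.

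The next lemma is an orthogonal form of the chamber ansatz; compare [BFZ96, KP14].

**Lemma 3.3.** *Let $\Gamma_0$ be the wiring diagram of a reduced word $(i_1,\dots,i_c)$ for $w_0$. There are regular functions $p_f$ on $X_{\rm top}$, one for each region $f$, which are units unless $f$ is a face and which satisfy the following.*

1. *No two $p_f$ vanish on a common divisor.*
2. *Where no $p_f$ vanishes, $g=R_{i_1}(\theta_1)\cdots R_{i_c}(\theta_c)\,\epsilon$ with $\epsilon$ a sign change. In terms of the four regions around the $j$th vertex,*
$$\sin^2\theta_j=\frac{p_\uparrow p_\downarrow}{p_\leftarrow p_\rightarrow}.$$
3. *The form $\prod_jd\theta_j/\sin\theta_j$ is, up to sign, the pullback of a rational form $\omega$ on $X$ with divisor $D_0-D$.*

*Proof.* Write $g=xw_0b$, with $x$ upper unitriangular and $b$ upper triangular. The flags $xs_{i_1}\cdots s_{i_j}F_\bullet$ lead from the standard flag $F_\bullet$ to $gF_\bullet$. They assign to each region $f$ at height $k$ a subspace $x\mathbb C^A$ with $|A|=k$, and distinct regions have distinct sets $A$. Let $p_f$ be the Gram determinant $\det(x^{\mathsf T}x)_{A,A}$. It equals $1$ on the leftmost region at height $k$, and $\delta_k^{-2}$ on the rightmost.

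(1) Give $x_{ab}$ degree $b-a$. By Cauchy–Binet, the top-degree part of $p_f$ is the square of the flag minor $\det x_{[k],A}$. The nonconstant flag minors are irreducible and pairwise nonproportional, since they cut out distinct translates of Schubert divisors. So the $p_f$ are pairwise coprime polynomials in $x$. The map $g\mapsto x$ is étale, and (1) follows.

(2) All the flags are nondegenerate, so consecutive ones differ by a rotation. Let the subspaces below and above the $j$th vertex be $F_\downarrow\subset F_\uparrow$, and let wires $a<b$ cross there. Project $xe_a$ and $xe_b$ to vectors $\xi$ and $\eta$ in the plane $F_\uparrow\cap F_\downarrow^\perp$. The angle between their lines is $\theta_j$. Their squared lengths are $p_\leftarrow/p_\downarrow$ and $p_\rightarrow/p_\downarrow$, and their Gram determinant is $p_\uparrow/p_\downarrow$. This gives the formula.

(3) Factor $x$ into root subgroups in the order of the crossings, with parameters $y_j$. The $j$th flag depends only on $y_1,\dots,y_j$, and $y_j$ enters through $\eta\mapsto\eta+y_j\xi$. Hence $\partial\cot\theta_j/\partial y_j=\pm p_\leftarrow/\sqrt{p_\uparrow p_\downarrow}$. Telescoping at each height gives
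$$\prod_j\frac{d\theta_j}{\sin\theta_j}=\pm\prod_j\sqrt{p_\leftarrow/p_\rightarrow}\;dy_j=\pm\Big(\prod_k\delta_k\Big)dx .$$
The invariant volume form on $O(m)$ is $(\prod\delta_k^2)\,dx$. It corresponds to the invariant rational section $\pi_0^{1-m}$ of $K_X$. Dividing it by $\prod\delta_k$ gives a form with divisor $-(D_1+\dots+D_{m-1})$. ∎

**Corollary 3.4.** *Each $X_\Gamma$ is dense in $X_\tau$. The webs on any reduced top diagram span $I$, both at $q=1$ and over $\mathbb Q(q)$.*

*Proof.* Extend $\Gamma$ to a top diagram $\Gamma_0$ by attaching $h$ crossings. Iterating (2) gives an étale map
$$\Phi:T^h\times X_\tau\to X_{\rm top},\qquad\Phi^{-1}(X_{\Gamma_0})=T^h\times X_\Gamma. \tag{6}$$
A point where no $p_f$ vanishes is the Lagrangian of the nonzero value of a regular web on $\Gamma_0$. By Lemma 3.2 it lies in $X_{\Gamma_0}$. This proves density. Spanning follows from (H) at $q=1$, and then for generic $q$ by semicontinuity. ∎

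In particular, $\ell$ is not isotropic at a general point of either stratum in Lemma 3.1.

## 4. Proving $E^1$ Convergence

Let $\bar s_\Gamma$ be the composite of $s_\Gamma$ with $W(\Gamma)\to\overline W(\Gamma)$. We extend it in three steps: to $X_\tau$, to $\overline X_\tau$, and to $X$. By (H), the result is a linear map on $I$ that inverts (1).

### 4.1 Face Relators Cancel Poles

**Proposition 4.1.** *The map $\bar s_\Gamma$ is regular on $X_\tau$.*

*Proof.* Since $X_\tau$ is smooth, it suffices to treat a prime divisor $P\subset X_\tau\setminus X_\Gamma$. We show that $\bar s_\Gamma$ is bounded along an analytic arc $L(t)$, where $L(0)$ is a general point of $P$ and the arc is otherwise general.

Take $\Gamma_0$ and $\Phi$ as in (6). Fix a general $\mathbf h\in T^h$, and put $g(t)=\Phi(\mathbf h,L(t))$. By Lemma 3.3(1), exactly one $p_f$ vanishes at $g(0)$. After a base change, it vanishes to order $2e$ and all the $z_j^{1/2}$ are Laurent series in $t$. Lemma 3.3(2) describes the angles:

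- At the left and right ends of $f$, one of $z_j^{\pm1}$ has order $e$.
- At the other corners of $f$, we have $\theta_j\in\pi\mathbb Z+O(t^e)$.
- At all other vertices, $\theta_j$ tends to an angle with nonzero sine.

Label $\Gamma_0$ by the operators $\rho_{i_j}(\theta_j)$, and multiply the labels at the two ends of $f$ by $t^{Ne/2}$. This gives a regular web $w_0(t)$ with bounded labels. Since $g(t)$ converges in $O(m)$, the value of $w_0(t)$ has order exactly $Ne$.

*Step 1: the web on the face $f$ has value $O(t^{Ne})$.* Let $f$ lie between wires $k$ and $k+1$. Each side label is a Pauli operator times $\rho(\phi)$, with $\phi=O(t^e)$. Move these Pauli operators past the right end of $f$. The two end labels then tend to nonzero multiples of projectors in $\{\Pi_0,\Pi_N\}$.

All other operators have invertible limits, and the limits lying between the two ends now commute with these projectors. The whole product tends to zero, so the two projectors differ. Up to symmetry, the end labels are therefore
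$$\sum_sO(t^{se})\,\Pi_s\qquad\text{and}\qquad\sum_{s'}O(t^{s'e})\,\Pi_{N-s'}.$$
Expand the side labels in powers of the angles $\phi$. A term of total degree $d$ acts on the two wires of $f$ by products of $d$ operators of the form $v\otimes1$ or $1\otimes v\gamma$. On $\Delta^{\otimes2}$ these are $\psi_1(v)$ and $\psi_2(v)(\gamma\otimes\gamma)$, so each shifts the index of $\Pi_s$ by $\pm1$. A nonzero term must have $s+d+s'\ge N$, which proves the estimate.

*Step 2: passing to $\Gamma$.* Write $w_0(t)=[a_1(t)]\cdots[a_h(t)]\,w(t)$, where $w(t)$ is a regular web on $\Gamma$. By (2) and (4), the Lagrangians of the labels $a_j(t)$ are determined by $\mathbf h$ up to sign changes. The same uniqueness shows that $\operatorname{ev}w(t)\in U_{\epsilon L(t)}$ for a sign change $\epsilon$. By equivariance we may ignore $\epsilon$.

The Lagrangians at the corners of $f$ leave the crossing stratum as $t\to0$, whereas those of the $a_j(t)$ do not. So $f$ is a face of $\Gamma$. By Step 1 and Lemma 2.3, the class of $w(t)$ in $\overline W(\Gamma)$ is $O(t^{Ne})$.

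Since the $a_j(t)$ are bounded, $\operatorname{ev}w(t)=t^{e'}u(t)$ with $e'\le Ne$ and $u(0)\ne0$. Lemma 3.2 gives $s_\Gamma(u(t))=t^{-e'}w(t)$, so $\bar s_\Gamma(u(t))$ is bounded. The translates of $u(0)$ by products of the $\psi_i(v_0)$ span $U_{L(0)}$. Hence $\bar s_\Gamma$ is bounded along the arc. ∎

### 4.2 Smoothings Force Vanishing at the Boundary

**Proposition 4.2.** *The map $\bar s_\Gamma$ is regular on the normalization of $\overline X_\tau$, and it vanishes over $\overline X_\tau\setminus X_\tau$.*

*Proof.* We induct on the construction of $\Gamma$. Inserting a cup is immediate, so let $\Gamma$ be $\Gamma'$ with a crossing attached at $i,i+1$.

Since $X_\tau$ is affine, its complement in the normalization has pure codimension one. It suffices to prove vanishing along each component $P$ of that complement. By Lemma 2.2, a general point of $P$ lies over a general point $L_*$ of a component of some $X_\sigma$ with $\operatorname{cr}(\sigma)=\operatorname{cr}(\tau)-1$.

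*Case 1: $\{i,i+1\}$ is not a chord of $\sigma$.* Take an arc through a general point of $P$, with image $L(t)\in X_\Gamma$ for $t\neq0$ and $L(0)=L_*$. Put $\lambda=\lim\ell(L(t))$. Semicontinuity gives $d_{L_*,\lambda}\le d_{\tau'}$.

Suppose $\lambda$ is isotropic, so that $\lambda\ne\ell(L_*)$. Of $\sigma$ and the matching obtained from it by exchanging $i$ and $i+1$, let $\sigma^+$ be the one in which these two chords cross. Lemma 3.1 gives $d_{L_*,\lambda}=d_{\sigma^+}$, and so $\sigma^+<\tau'$. But $\operatorname{cr}(\sigma^+)\ge\operatorname{cr}(\tau')$, contrary to Lemma 2.2.

So $\lambda$ is not isotropic, and $L(t)=R_i(\theta(t))L'(t)$ with $\theta(t)$ convergent and $L'(t)\in X_{\Gamma'}$ for $t\ne0$. Now apply (5). If $L'(0)\notin X_{\tau'}$, then $\bar s_{\Gamma'}$ tends to zero by induction. Otherwise $\bar s_{\Gamma'}$ is bounded by Proposition 4.1, and $L_*\notin X_\tau$ forces $\theta(0)\in\pi\mathbb Z$. The new label then tends to a smoothing. In either case $\bar s_\Gamma$ tends to zero.

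*Case 2: $\{i,i+1\}$ is a chord of $\sigma$.* The torus $SO(H)$ acts nontrivially on each component of $\overline X_\tau$. It fixes $X_\sigma$ pointwise, and hence fixes $P$ pointwise. So the weight of a semi-invariant rational function equals its order along $P$ times the weight of the conormal line.

The fiber $U_{L_*}$ lies in the image of $\Pi_0$ or $\Pi_N$, say the former. Choose a global section $\varphi_0$ of $\mathcal O(N)$ that factors through $\Pi_0$ and is nonzero at $L_*$. Dividing the global weight sections by $\varphi_0$ gives affine coordinates near $L_*$, with weights $z^{-s}$ for $s\ge0$. As the action is nontrivial, some coordinate with $s>0$ is nonzero on the component containing $P$. Therefore functions of weight $z^{-s}$ with $s>0$ vanish along $P$.

Substitute (3) into (5). The terms with $s=0$ and $s=N$ are smoothings, and so they vanish in $\overline W(\Gamma)$. Each matrix coefficient of $\bar s_\Gamma/\varphi_0$ is thus a sum of functions of weight $z^{-s}$ with $0<s<N$. It vanishes along $P$. ∎

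### 4.3 The Strata Are Log Canonical Centers

We use the following theorem of Ambro and Fujino [Amb03], [Fuj11, §§8–9].

**Theorem 4.3.** *Let $(X,D)$ be a complex projective log canonical pair, and let $Y$ be a reduced union of log canonical centers. Then $Y$ is seminormal. If $\mathcal L$ is a line bundle and $\mathcal L-(K_X+D)$ is ample, then $H^0(X,\mathcal L)\to H^0(Y,\mathcal L)$ is surjective.*

**Proposition 4.4.** *The pair $(X,D)$ of Section 3.1 is log canonical. If $\tau$ is not the top matching, every component of $\overline X_\tau$ is a log canonical center.*

*Proof.* The statement does not involve $N$, so take $N$ even. Fix a top wiring diagram and a sign change $\epsilon$. The product in Lemma 3.3(2) is a generically finite rational map from $B=(\mathbb P^1)^c$, with coordinates $z_j$, onto a component of $X$. Let $\partial B$ be the normal crossing divisor on which some $z_j\in\{0,\infty,\pm1\}$. The form $\omega$ pulls back to a constant multiple of $\prod dz_j/(z_j^2-1)$.

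Let $\nu$ be a divisorial valuation of $\mathbb C(B)$. It restricts to $e\nu_0$, where $\nu_0$ is a divisorial valuation over $X$, and every $\nu_0$ over this component arises in this way. The log discrepancies are
$$a(\nu;B,\partial B)=1+\operatorname{ord}_\nu\omega-\sum_j|\nu(z_j)|,\qquad e\,a(\nu_0;X,D)=1+\operatorname{ord}_\nu\omega-\nu(D_0).$$

Rescale each label (3) so that it is regular and nonzero near the center of $\nu$. Let $u$ be the value of the resulting web. Before rescaling, this value is $\rho(g)u_0$, where $\rho(g)$ is the lift of $g$. That vector pairs with $\pi_0^{N/2}$ to a nonzero constant, so its order is $-\frac N2\nu(D_0)$. Rescaling adds $\frac N2\sum|\nu(z_j)|$ to the order. Hence
$$e\,a(\nu_0;X,D)=a(\nu;B,\partial B)+\tfrac2N\,\nu(u). \tag{7}$$
Both terms are nonnegative, so $(X,D)$ is log canonical.

Now extend a reduced diagram $\Gamma$ for $\tau$ to a top diagram $\Gamma_0$. Given $L\in X_\Gamma$, take a regular web on $\Gamma$ with nonzero value in $U_L$, and label the added vertices by the identity. Read this web in the wiring direction and move all Pauli operators to the cups. We obtain a sign change $\epsilon$ and a point of $B$, at which $z_j\in\{0,\infty,\pm1\}$ exactly for the added vertices.

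Moving within the open stratum $B'$ of $\partial B$ through this point only varies the regular labels on $\Gamma$. So $u$ is nonzero on $B'$, and $B'$ maps into $X_\tau$. Apply (7) to the blow-up of the closure of $B'$. Both terms vanish, so the closure of the image of $B'$ is a log canonical center. Finitely many of these images cover the dense set $X_\Gamma$, so their closures include all components of $\overline X_\tau$. ∎

### 4.4 Proof of Theorem 1.1

By Fact 2.1, the relators (R2) and (R3) rewrite any web with at most $c$ vertices as a combination of webs on the $\Gamma_\tau$ with $\operatorname{cr}(\tau)\le c$. Only relators of degree at most $c$ are used. So (1) is surjective, and the filtration exhausts $I$ by Corollary 3.4.

*Injectivity at $q=1$.* Fix $\tau$ with $\operatorname{cr}(\tau)=c$, and let $Y=\bigcup_{\operatorname{cr}(\sigma)\le c}X_\sigma$. By Lemma 2.2, $Y$ is closed and $X_\tau$ is open in $Y$. By Proposition 4.4, $Y$ is either $X$ or a union of log canonical centers.

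Extend $\bar s_{\Gamma_\tau}$ from $X_\tau$ to $Y$ by zero. By Proposition 4.2, this extension is regular on the normalization of $Y$ and constant on its fibers. Since $Y$ is seminormal, it is regular on $Y$.

Its matrix coefficients are sections of $\mathcal O(N)$, and
$$\mathcal O(N)-(K_X+D)=\mathcal O(N-2)$$
is ample. By Theorem 4.3 they extend to $X$. By (H) we obtain a linear map $\Psi_\tau:I\to\overline W(\Gamma_\tau)$.

Regular webs span, so Lemma 3.2 shows that $\Psi_\tau\circ\operatorname{ev}$ is the quotient map on $W(\Gamma_\tau)$. It also shows that $\Psi_\tau\circ\operatorname{ev}$ is zero on every other $W(\Gamma_\sigma)$ with $\operatorname{cr}(\sigma)\le c$. The maps $\Psi_\tau$ therefore invert (1).

*Injectivity for generic $q$.* The defining relations of $\overline W(\Gamma_\tau)$ specialize to those at $q=1$. Hence
$$\sum_\tau\dim\overline W_q(\Gamma_\tau)\le\sum_\tau\dim\overline W_1(\Gamma_\tau)=\dim I_1=\dim I_q.$$
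The surjections (1) must therefore be isomorphisms.

*Convergence.* Let $w$ be a combination of webs with at most $c$ vertices and value zero. Modulo relators of degree at most $c$, it equals $\sum_{\operatorname{cr}(\tau)=c}w_\tau$ plus terms of lower degree, where $w_\tau\in W(\Gamma_\tau)$. By (1), each $w_\tau$ vanishes in $\overline W(\Gamma_\tau)$. So relators (R1) and (R4) of degree $c$ lower the degree of $w$. By induction on $c$, the relation $w$ is a combination of relators of degree at most $c$. This proves both that the relators are complete and that the presentation is $E^1$ convergent. ∎

## 5. The Euclidean Building and Geometric Satake

In this section $q=1$, and edges again carry irreducible spin modules. We compare webs with Satake vectors by cutting both along intervals of legs.

Let $\mathrm{Gr}$ be the affine Grassmannian of the group dual to $\mathrm{Spin}(N)$, viewed inside the Euclidean building. Distances in $\mathrm{Gr}$ are dominant weights $\mu=(\mu_1,\dots,\mu_n)$. The norm $|\mu|=2\mu_1$ turns them into an ordinary metric in which spin edges have length one.

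A **disk of shape $\Gamma$** spanning a polygon is a map from the regions of $\Gamma$ to $\mathrm{Gr}$. It must send adjacent regions to points at spin distance, and the boundary regions to the vertices of the polygon.

Spin weights are minuscule, so we may use two facts from [FKK13, §§3–4].

- Recording the generic distances from any fixed vertex gives a bijection between components $Z$ and dominant paths from $0$ to $0$ with the prescribed steps.
- Up to signs, morphisms are top homology classes, and they compose by convolution.

A convolution is supported on the composite of the supports. So, as in [FKK13, Theorem 1.3], if $[Z]$ occurs in a web on $\Gamma$, then every polygon in $Z$ bounds a disk of shape $\Gamma$.

For an interval $J$ of legs, let $d_Z(J)$ be the norm of the generic distance between the two polygon vertices bounding $J$. Let $d_\Gamma(J)$ be the least number of edges crossed by a path between the corresponding regions.

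The moves of Fact 2.1(1) preserve $d_\Gamma$, and smoothing does not increase it. If $\Gamma$ is reduced with matching $\tau$, then $d_\Gamma=d_\tau$. This is clear for straight chords, and follows in general by triangle moves.

*Proof of Theorem 1.2.* For each $\tau$, choose webs $\mathcal B_\tau$ that give a basis of $\overline W(\Gamma_\tau)$. By Theorem 1.1, their union is a basis of $I$.

Let $I_J^k\subset I$ consist of the invariants that factor, between $J$ and its complement, through irreducibles $V_\mu$ with $|\mu|\le k$. Every summand of a product of $k$ spin modules has $|\mu|\le k$. Conversely, $V_\mu$ occurs in a product of $|\mu|$ spin modules. Indeed, $\mu$ is a sum of $\lfloor\mu_1\rfloor$ highest weights from the $\Lambda^j$ and at most one spin weight.

So $I_J^k$ is spanned by the webs with $d_\Gamma(J)\le k$. Reducing such a web does not increase $d_\Gamma$. Hence $I_J^k$ is spanned by the $\mathcal B_\tau$ with $d_\tau(J)\le k$.

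By the support property and the triangle inequality, these webs involve only vectors $[Z]$ with $d_Z(J)\le k$. Counting dominant paths from one end of $J$ shows that there are exactly $\dim I_J^k$ such components. So these $[Z]$ also span $I_J^k$.

For any integer function $d$ on intervals, put $I_{\le d}=\bigcap_JI_J^{d(J)}$. The quotient $I_{\le d}/\sum_{d'<d}I_{\le d'}$ now has two bases: the webs in the $\mathcal B_\tau$ with $d_\tau=d$, and the vectors $[Z]$ with $d_Z=d$. Thus each $d_Z$ equals $d_{\tau(Z)}$ for a unique matching $\tau(Z)$, and part 1 follows.

By part 1, $[Z]$ occurs in some web on any given reduced diagram for $\tau(Z)$. So its polygons bound disks of that shape. Conversely, suppose a generic polygon of $Z$ bounds a disk of shape $\Gamma$. Reduce $\Gamma$ to a diagram with matching $\sigma$. Then $d_Z\le d_\Gamma=d_\sigma$, so Lemma 2.2 gives $\operatorname{cr}(\tau(Z))\le\operatorname{cr}(\sigma)$. This is at most the number of vertices of $\Gamma$, which proves part 2.

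Part 3 follows from parts 1 and 2 together with Lemma 2.2. ∎

## 6. Examples

We close by writing out the first new case and showing that the bound on face size cannot be lowered.

### 6.1 The $B_3$ Spider

For $N=7$, the vertex labels are spanned by the projectors $P_0,\dots,P_3$ of $S\otimes S$ onto the $\Lambda^k$. Modulo smoothings, $P_0=0$ and $P_1+P_2+P_3=0$, so two labels remain. Apart from wheels with a smoothing, (R4) says that the wheels of the following types vanish, in any order of the entries:
$$(1,1,1),\quad(1,2,2),\quad(1,1,3),\quad(1,1,1,2),\quad(1,1,1,1,1).$$
The only triangle that survives is $(2,2,2)$. On six points there are $5,6,3,1$ matchings with $0,1,2,3$ crossings. So (1) gives
$$\dim\operatorname{Inv}(S^{\otimes6})=5+6\cdot2+3\cdot4+1=30.$$
This agrees with the multiplicities $4,3,2,1$ in $S^{\otimes3}$.

### 6.2 Faces with $N-2$ Sides Are Needed

Let $N\ge6$, and consider the $(N-2)$-gon with every $k_j=1$. Its relator is nonzero modulo smoothings, because a label factoring through $\Lambda^1$ is not a combination of smoothings. The diagram has no other face and admits no triangle move. Every other relator on it involves a smoothing. Omitting this relator therefore destroys $E^1$ convergence.

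For $N=6$ it is the horizontal square relator of [Hag18], and for $N=7$ it is the pentagon above.
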